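# Systole, genus and gonality of Teichmüller curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the area of a Teichmüller curve in a fixed moduli space is bounded by a fixed power of the dilatation of any hyperbolic element of its Veech group. We deduce that a Teichmüller curve of area $A$ has genus $A/4\pi+O(A^{1-\beta})$ and gonality at least $cA^{\beta}$, where $\beta>0$. In particular, each moduli space contains only finitely many Teichmüller curves of bounded genus or bounded gonality. In every stratum, the orbit graphs of reduced origamis have genus linear in their size and expand on sets of polynomial size. No classification of Teichmüller curves is used.

## 1. Introduction

Fix $g,p$ with $3g-3+p\ge2$. Let $X$ be a closed Riemann surface of genus $g$ with an ordered set $P$ of $p$ marked points. Let $q\neq0$ be a quadratic differential on $X$ whose poles are simple and lie in $P$. The derivatives of the orientation-preserving affine homeomorphisms of $(X,q)$ fixing $P$ pointwise form the *Veech group* $\Gamma\subset\mathrm{PSL}_2(\mathbb R)$.

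If $\Gamma$ is a lattice, $V=\mathbb H/\Gamma$ is a *Teichmüller curve* in $\mathcal M_{g,p}$. Triples in the same $\mathrm{GL}_2^+(\mathbb R)$-orbit define the same curve. If moreover $p=0$ and $q=\omega^2$, we call $(X,\omega)$ a *Veech surface*.

Give $V$ the metric of curvature $-1$, and write:

- $A(V)$ for its area;
- $\ell(V)$ for its systole, the least translation length of a hyperbolic element of $\Gamma$;
- $k(V)$ for its total number of cusps and orbifold points;
- $\overline V$ for the closed Riemann surface obtained by filling in the cusps.

The genus and gonality of $V$ are those of $\overline V$. The gonality is the least degree of a nonconstant holomorphic map to $\mathbb P^1$. Every Teichmüller curve has a cusp [Ve], so $A(V)\ge\pi/3$. By Gauss–Bonnet,
$$\operatorname{genus}(V)=\frac{A(V)}{4\pi}+1-\frac12\sum_{i=1}^{k(V)}\Big(1-\frac1{m_i}\Big),\tag{1}$$
where the $m_i\in\{2,3,\dots,\infty\}$ are the orders of the orbifold points and cusps.

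We answer the following question. *Does the genus tend to infinity along every sequence of distinct Teichmüller curves in a fixed moduli space?* This is the analogue of Rademacher's problem on congruence subgroups of bounded genus.

### Previous results

The answer was known for special families whose components have been classified.

- Mukamel [Mu] counted the orbifold points of the Weierstrass curves $W_D$ in $\mathcal M_2$. Using [Ba, Mc2], he deduced that their components have genus $D^{3/2+o(1)}$.
- Torres-Teigell and Zachhuber [TZ] extended his method to the Prym curves in genus three and four. Jeffreys and Matheus [JM] completed the proof of genus growth for Prym curves of square discriminant.

Beyond these families, the best results I know are the conditional theorems of [JM].

- They obtain genus growth for families of arithmetic curves in $\mathcal H(1,1)$, assuming Zmiaikou's conjecture and the parity conjecture.
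- They obtain it for arithmetic curves in hyperelliptic components along a density-one subsequence, assuming a conjecture on orbit sizes.
- They prove that the genus of origami orbit graphs tends to infinity in $\mathcal H(2)$ and the Prym loci. They extend this conditionally to other families in strata with at most two zeros.

In general, it was known that a fixed moduli space contains finitely many Teichmüller curves of bounded *area* [Mc3, SW], and finitely many of bounded systole (Thurston and Veech; see [SW]).

### New results

**Theorem 1.** *Let $(X,\omega)$ be a Veech surface of genus $g\ge2$ with zero set $\Sigma$ and Teichmüller curve $V$. Let $d$ be the degree of its trace field, and put*
$$N=2g+|\Sigma|-1,\qquad \kappa=d(N-2)(2N-3).$$
*If the Veech group contains a hyperbolic element of spectral radius $\lambda$, then*
$$A(V)\le C_g\,\lambda^{\kappa},$$
*where $C_g$ depends only on $g$.*

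Since $d\le g$ and $N\le4g-3$, we have $\kappa<32g^3$.

**Theorem 2.** *There are $\beta,c,C>0$, depending only on $(g,p)$, such that every Teichmüller curve $V$ in $\mathcal M_{g,p}$, of area $A$, satisfies:*

*(a) $\beta\log A-C\le\ell(V)\le8\log(A+1)$;*

*(b) $k(V)\le CA^{1-\beta}$;*

*(c) $|\operatorname{genus}(V)-A/4\pi|\le CA^{1-\beta}$;*

*(d) $\operatorname{gon}(V)\ge cA^{\beta}$.*

*Moreover, for $x\ge1$, at most $Cx^C$ Teichmüller curves in $\mathcal M_{g,p}$ have genus or gonality at most $x$.*

For curves generated by Veech surfaces one can take $\beta=1/(6\kappa)$. Part (a) is the counterpart of the logarithmic systole growth of congruence surfaces [BS].

**Corollary 3.** *Only finitely many Teichmüller curves in $\mathcal M_{g,p}$ have a Veech group generated by elliptic and parabolic elements. For each $D\geq 1$, all but finitely many Teichmüller curves $V$ in $\mathcal M_{g,p}$ have the following property: any model of $\overline V$ over a number field has only finitely many points of degree at most $D$ over that field.*

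A square-tiled surface, or *origami*, is *reduced* if its relative periods generate $\mathbb Z[i]$. Primitive origamis of genus at least two are reduced. The *orbit graph* of an $\mathrm{SL}_2(\mathbb Z)$-orbit $\mathcal O$ has vertex set $\mathcal O$ and edges from each $x$ to $Tx$ and $Sx$, where
$$T=\begin{pmatrix}1&1\\0&1\end{pmatrix},\qquad S=\begin{pmatrix}1&0\\1&1\end{pmatrix}.$$

**Theorem 4.** *Fix a stratum of genus $g\ge2$ and dimension $N$. There are $\beta,\theta,c,C>0$ such that the orbit $\mathcal O$ of every reduced $n$-square origami in the stratum satisfies:*

*(a) $|\mathcal O|\ge c\,n^{1/(4N-8)}$;*

*(b) each $\gamma\ne\pm I$ in $\mathrm{SL}_2(\mathbb Z)$ fixes at most $C_\gamma|\mathcal O|^{1-\beta}$ points of $\mathcal O$, with $C_\gamma$ independent of $\mathcal O$;*

*(c) the orbit graph has genus at least $|\mathcal O|/6-C|\mathcal O|^{1-\beta}$;*

*(d) at least $\varepsilon_0|B|$ edges leave every set $B\subset\mathcal O$ with $|B|\le c|\mathcal O|^\theta$, where $\varepsilon_0>0$ is an absolute constant.*

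Theorems 2 and 4 make the conditional genus theorems of [JM] unconditional and quantitative. They also remove the restrictions on the stratum and the passage to a subsequence. McMullen's conjecture that the orbit graphs in $\mathcal H(2)$ are expanders is not proved here, since (d) covers only small sets. The exponents are not optimized.

### Method

In Mukamel's work, a symmetry of a surface, combined with real multiplication, pins the surface down by bounded integral data that can be counted. He applies this to automorphisms of finite order, and finds that orbifold points are few compared with the area.

Our argument also counts bounded integral data, but for a *hyperbolic* affine symmetry. One such symmetry bounds the denominators of a normalized area form along the whole Teichmüller curve. Real multiplication, together with Möller's torsion theorem, bounds the Galois conjugates of that form. Counting the possible forms proves Theorem 1.

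Two nearby orbifold points or cusps would produce a short hyperbolic element. They are therefore far apart, and so they are few. The qualitative finiteness statements need only this second step (§4) and the Thurston–Veech finiteness result. Theorem 1 supplies all the rates.

## 2. Quoted results

Let $(X,\omega)$ be a Veech surface with trace field $K\subset\mathbb R$ and ring of integers $\mathcal O_K$.

**(F1)** ([Mc1, Thm. 5.3], [KS, Appendix].) Let $\phi$ be an affine automorphism whose derivative has eigenvalues $\mu^{\pm1}$, with $\lambda=|\mu|>1$. Then $\mu^{\pm1}$ are simple eigenvalues of $\phi^*$ on $H^1(X;\mathbb R)$. All other eigenvalues have modulus strictly between $\lambda^{-1}$ and $\lambda$. Also $K=\mathbb Q(\mu+\mu^{-1})$.

**(F2)** (Real multiplication; [Mö1, Props. 2.4, 2.6, Thm. 2.7].) The field $K$ is totally real, of degree $d\le g$. The plane spanned by $\operatorname{Re}\omega$ and $\operatorname{Im}\omega$ in $H^1(X;\mathbb R)$ is defined over $K$. Its conjugate under each embedding $\sigma:K\to\mathbb R$ is spanned by the real and imaginary parts of a holomorphic one-form $\omega_\sigma$. We take $\omega_{\rm id}=\omega$.

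**(F3)** (Torsion; [Mö2], see also [Fi, Thm. 1.3 and Rem. 1.5].) Differences of zeros of $\omega$ are torsion in the factor of the Jacobian determined by the $\omega_\sigma$. That is, for each $c\in H_1(X,\Sigma;\mathbb Z)$ there is $\hat c\in H_1(X;\mathbb Q)$ with $\int_c\omega_\sigma=\int_{\hat c}\omega_\sigma$ for all $\sigma$.

**(F4)** (Uniform non-divergence; [EM, At], see the start of the proof of [EMM, Thm. 2.3].) Each stratum of unit-area translation surfaces contains a compact set that carries at least half the invariant measure of every closed $\mathrm{SL}_2(\mathbb R)$-orbit.

## 3. The area form and Theorem 1

Put $H=H^1(X,\Sigma;\mathbb Z)$, which has rank $N$. Let $\langle\cdot,\cdot\rangle$ be the cup product, pulled back to $H_{\mathbb R}$ from $H^1(X;\mathbb R)$. For a nonzero holomorphic one-form $\eta$ define
$$\|\eta\|^2=\langle\operatorname{Re}\eta,\operatorname{Im}\eta\rangle,\qquad e_\eta=\frac{[\operatorname{Re}\eta]\wedge[\operatorname{Im}\eta]}{\|\eta\|^2}\in\Lambda^2H_{\mathbb R}.$$
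As an alternating form on relative homology,
$$e_\eta(c,c')=\|\eta\|^{-2}\operatorname{Im}\Big(\overline{\textstyle\int_c\eta}\ \textstyle\int_{c'}\eta\Big).\tag{2}$$

Call a nonzero $\delta\in\mathcal O_K$ a *denominator* of $(X,\omega)$ if $\delta e_\omega$ takes values in $\mathcal O_K$ on $H_1(X,\Sigma;\mathbb Z)$. The action of $\mathrm{SL}_2(\mathbb R)$ does not change $e_\omega$. Hence a denominator of one surface is a denominator of every surface in its orbit. Write $|\delta|_\infty=\max_\sigma|\sigma(\delta)|\ge1$.

**Lemma 5.** *Let $\phi$ and $\lambda$ be as in (F1). Then $(X,\omega)$ has a denominator $\delta$ with $|\delta|_\infty\le(4\lambda)^{N-2}$. Both $K$ and $\delta$ are determined by the characteristic polynomial $\chi$ of $\phi^*$ on $H$.*

*Proof.* The map $\phi$ permutes $\Sigma$, so $\phi^*$ has finite order on the kernel of $H\to H^1(X;\mathbb Z)$. By (F1), $\mu^{\pm1}$ are simple roots of $\chi$, and $\mu$ is the unique root of largest modulus. All roots have modulus in $[\lambda^{-1},\lambda]$.

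Put $t=\mu+\mu^{-1}\in\mathcal O_K$ and factor
$$\chi(x)=(x^2-tx+1)\,\psi(x),\qquad\psi\in\mathcal O_K[x].$$
Define $\delta=\psi(\mu)\psi(\mu^{-1})$. This is the resultant of the two factors, so it is a nonzero element of $\mathcal O_K$. Both $\delta$ and $K=\mathbb Q(t)$ depend only on $\chi$.

Scale $\omega$ to have area one. Let $a=[\operatorname{Re}\omega]$ and $b=[\operatorname{Im}\omega]$, and let $L\subset H_{\mathbb R}$ be their span. Since $\langle a,b\rangle=1$, there is a $\phi^*$-invariant splitting $H_{\mathbb R}=L\oplus L^\perp$. The projection onto $L$ is
$$\Pi(u)=\langle u,b\rangle a+\langle a,u\rangle b.$$
The characteristic polynomials of $\phi^*$ on $L$ and $L^\perp$ are $x^2-tx+1$ and $\psi$. Thus $\psi(\phi^*)$ vanishes on $L^\perp$ and has determinant $\delta$ on $L$.

Lift an integral symplectic basis of $H^1(X;\mathbb Z)$ to elements $u_i,v_i\in H$, and put $\Theta=\sum u_i\wedge v_i$. Then
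$$(\Lambda^2\Pi)\Theta=\sum_i\big(\langle u_i,b\rangle\langle a,v_i\rangle-\langle a,u_i\rangle\langle v_i,b\rangle\big)\,a\wedge b=\langle a,b\rangle\,a\wedge b=e_\omega.$$
Consequently $\delta e_\omega=(\Lambda^2\psi(\phi^*))\Theta$. This lies in $\Lambda^2H\otimes\mathcal O_K$, so $\delta$ is a denominator.

Finally, fix $\sigma$. We have $\chi=(x^2-\sigma(t)x+1)\psi^\sigma$, so $|\sigma(t)|\le2\lambda$. The $N-2$ roots $\nu$ of $\psi^\sigma$ are roots of $\chi$, and their product is $\pm1$. Therefore
$$|\sigma(\delta)|=\prod_\nu|\nu^2-\sigma(t)\nu+1|=\prod_\nu|\nu+\nu^{-1}-\sigma(t)|\le(4\lambda)^{N-2}.\qquad\square$$

**Lemma 6.** *For all $c,c'\in H_1(X,\Sigma;\mathbb Z)$ and all embeddings $\sigma$,*
$$\sigma(e_\omega(c,c'))=e_{\omega_\sigma}(c,c').$$

*Proof.* By (F3) and (2), we may replace $c,c'$ by rational absolute classes. Let $u,v\in H^1(X;K)$ be a basis of the plane in (F2). On absolute homology $e_\omega=u\wedge v/\langle u,v\rangle$, because this expression is independent of the basis. Applying $\sigma$ gives $u^\sigma\wedge v^\sigma/\langle u^\sigma,v^\sigma\rangle$, which is $e_{\omega_\sigma}$ by (F2). $\square$

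Lemma 6 lets us bound Galois conjugates by Hodge norms, a device also used in [Mc4].

**Proposition 7.** *Fix a stratum of dimension $N$, a field $K\subset\mathbb R$ of degree $d\le g$, and $0\ne\delta\in\mathcal O_K$. The Teichmüller curves from this stratum with trace field $K$ and denominator $\delta$ have total area at most*
$$C\,|\delta|_\infty^{\,d(2N-3)},$$
*where $C$ depends only on the stratum.*

*Proof.* Let $\widetilde{\mathcal H}$ be the space of marked translation surfaces of the given type. The marking identifies all relative cohomology groups with a fixed $H$. The period map $y\mapsto(a_y,b_y)\in H_{\mathbb R}^2$ is a $\mathrm{GL}_2^+(\mathbb R)$-equivariant local homeomorphism. On the unit-area locus $\widetilde{\mathcal H}_1$ write $e_y=a_y\wedge b_y$. Fix a compact neighbourhood $\Omega$ of $I$ in $\mathrm{GL}_2^+(\mathbb R)$, and let $\Omega_1=\Omega\cap\mathrm{SL}_2(\mathbb R)$.

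*Step 1: locally, $e_y$ determines a bounded piece of an orbit.* For $y,z\in\widetilde{\mathcal H}_1$ set
$$M(y,z)=\begin{pmatrix}\langle a_y,b_z\rangle&\langle a_z,a_y\rangle\\ \langle b_y,b_z\rangle&\langle a_z,b_y\rangle\end{pmatrix}.$$
This is continuous, and $M(z,z)=I$. Given a point of $\widetilde{\mathcal H}_1$, choose an open neighbourhood $U\subset\widetilde{\mathcal H}$ on which the period map is injective. By continuity, the point has a compact neighbourhood $Q\subset U\cap\widetilde{\mathcal H}_1$ such that
$$M(y,z)\in\Omega\quad\text{and}\quad M(y,z)z\in U\qquad(y,z\in Q).$$

Suppose $y,z\in Q$ and $e_y=e_z$. Then $(a_y,b_y)$ and $(a_z,b_z)$ span the same plane. The change of basis is $M(y,z)$, and it has determinant one. So $y$ and $M(y,z)z$ have the same periods, and hence are equal. Thus $y\in\Omega_1z$.

Choose finitely many such sets $Q_1,\dots,Q_J$ whose images cover the compact set of (F4). They depend only on the stratum.

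*Step 2: few forms occur.* Fix a basis $c_1,\dots,c_N$ of integral relative homology. The unit sphere bundle of the Hodge bundle over $\bigcup Q_j$ is compact. So there is $C_0\ge1$ with
$$\Big|\int_{c_i}\eta\Big|\le C_0\|\eta\|$$
for every $i$ and every holomorphic one-form $\eta$ on every surface in $\bigcup Q_j$.

Let $y\in\bigcup Q_j$ lie over one of the orbits being counted. The matrix $B_{ij}=\delta e_y(c_i,c_j)$ is alternating of rank two, with entries in $\mathcal O_K$. By Lemma 6 applied to $y$, and by (2), all conjugates of its entries have modulus at most $R=C_0^2|\delta|_\infty$.

At most $(2R+1)^d$ elements of $\mathcal O_K$ satisfy this bound. To see this, divide $[-R,R]^d$ into $(\lfloor2R\rfloor+1)^d$ cubes of side less than one. Two algebraic integers in the same cube have a difference of absolute norm less than one, so they are equal.

Some entry $B_{ij}$ is nonzero. The Plücker relations
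$$B_{ij}B_{rs}=B_{ir}B_{js}-B_{is}B_{jr}$$
then determine $B$ from the $2N-3$ independent entries in rows $i$ and $j$. Hence at most $N^2(2R+1)^{d(2N-3)}$ forms $e_y$ occur.

*Step 3: volume.* By Steps 1 and 2, the part of our orbits inside the compact set of (F4) is covered by the images of at most $JN^2(2R+1)^{d(2N-3)}$ sets $\Omega_1z$. Each image has Haar volume at most that of $\Omega_1$. By (F4), this part carries at least half the total volume of the orbits. The volume of an orbit is a fixed multiple of the area of its Teichmüller curve, up to a factor of two. $\square$

Theorem 1 follows by applying Proposition 7 to the denominator given by Lemma 5. $\square$

## 4. Lattices with large systole

In this section $V=\mathbb H/\Gamma$ is any noncompact hyperbolic orbifold of finite area. Write $A,\ell,k$ for its invariants, and put $s=\sinh(\ell/8)$. The commutator argument in the next lemma appears in a related form in [SW].

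**Lemma 8.** *We have $2s\le A$ and $k(2s-\pi)\le A$.*

*Proof.* Let $\xi\in\mathbb H\cup\partial\mathbb H$ be an elliptic or parabolic fixed point of $\Gamma$. Choose a generator $\gamma_\xi$ of its stabilizer $\Gamma_\xi$, taking the rotation by $2\pi/m$ if $|\Gamma_\xi|=m<\infty$. Define
$$D_\xi=\{z\in\mathbb H:\operatorname{dist}(z,\gamma_\xi z)<\ell/4\}.$$

If $\xi\ne\xi'$, then $\gamma_{\xi'}$ does not fix $\xi$. We check that the commutator $[\gamma_\xi,\gamma_{\xi'}]$ is hyperbolic.

- If $\gamma_\xi$ is parabolic, normalize it to $z\mapsto z\pm1$. The commutator has trace $2+c^2$, where $c\neq0$ is the lower left entry of $\gamma_{\xi'}$.
- If $\gamma_\xi$ is elliptic, put $\xi=0$ in the disc model. The commutator has trace $2+4|b|^2\sin^2(\pi/m)$, where $b\ne0$ is an off-diagonal entry of $\gamma_{\xi'}\in\mathrm{SU}(1,1)$.

This commutator would move a point of $D_\xi\cap D_{\xi'}$ by less than $\ell$, which is impossible. So the sets $D_\xi$ are pairwise disjoint. Since $\Gamma$ permutes them, the quotients $D_\xi/\Gamma_\xi$ give $k$ disjoint embedded regions in $V$.

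For $z\mapsto z+1$, the displacement $\Delta$ satisfies $\sinh(\Delta/2)=1/(2\operatorname{Im}z)$. A cusp region therefore has area $2s$.

For a rotation, $\sinh(\Delta/2)=\sin(\pi/m)\sinh r$ at distance $r$ from the centre. So $D_\xi$ is a disc whose radius satisfies $\sinh r=s/\sin(\pi/m)\ge sm/\pi$. Its quotient has area
$$\frac{2\pi}m(\cosh r-1)\ge2s-\pi.$$
Both inequalities follow. $\square$

Next we pass to the compactification by capping off the cusps and cone points, in the spirit of Brooks [Br].

**Lemma 9.** *If $s>2\pi$, then $\overline V$ has genus at least two, and its own hyperbolic metric has systole at least $\ell/3$.*

*Proof.* Identify $\mathbb H/\Gamma_\xi$, with any puncture filled in, with the unit disc centred at the image of $\xi$. In the coordinate $e^{-u+i\vartheta}$, the metric is $w(u)^2(du^2+d\vartheta^2)$, where
$$w(u)=\frac1{m\sinh(u/m)}\qquad(w(u)=1/u\text{ if }m=\infty).$$
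We have $(w'/w)^2=w^2+m^{-2}$. The displacement formulas above give $\sinh(\Delta/2)\le\pi w$. Since $s>2\pi$, the *caps* $\{w\le2\}$ are disjoint closed discs in $\overline V$.

Define $u_1,\tau,v>0$ by
$$w(u_1)=2,\qquad\tau^2=\frac{3+m^{-2}}4,\qquad\sinh v=\frac1{2\tau}.$$
On the cap $u\ge u_1$, replace $w$ by
$$\tilde w(u)=\frac1{\tau\sinh(u-u_1+v)}.$$
At $u_1$, both functions have value $2$ and logarithmic derivative $-\sqrt{4+m^{-2}}$. The new cap is a smooth round disc of curvature $-\tau^2$ and circumference $4\pi$.

We obtain a conformal $C^{1,1}$ metric $\tilde\rho$ on $\overline V$ with curvature at most $-3/4$ almost everywhere. By Gauss–Bonnet, the genus is at least two.

Let $\rho_0$ be the hyperbolic metric of $\overline V$. We use Ahlfors' argument. The function $f=\log(\sqrt3\,\tilde\rho/2\rho_0)$ has local Laplacian at least $\frac34\tilde\rho^2-\rho_0^2$. It is thus strictly subharmonic where it is positive, and cannot have a positive maximum. Hence $\tilde\rho\le(2/\sqrt3)\rho_0$.

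A new cap has radius $r$ with $\sinh(\tau r)/\tau=2$. Since $\tau\le1$, we get $\sinh r\ge2$ and $r>1.44$. Consider two boundary points at angular distance $\vartheta\le\pi$. Comparison with Euclidean polar coordinates shows that any path joining them in the cap has length at least $2r\sin(\vartheta/2)\ge2r\vartheta/\pi$. The shorter boundary arc has length $2\vartheta$. Replacing the path by this arc multiplies its length by at most $\pi/r<2.2$.

Now take a shortest closed $\rho_0$-geodesic, of length $\ell_0$. It is not contained in a cap. It meets the cap boundaries finitely often, since all these curves are real analytic. Replace each passage through a cap by a boundary arc.

The resulting loop avoids the interiors of the caps and is noncontractible in $\overline V$. Its length in $V$ is at most $2.2\cdot(2/\sqrt3)\ell_0<3\ell_0$. The natural map $\Gamma\to\pi_1(\overline V)$ kills all elliptic and parabolic elements, so the loop represents a hyperbolic element. Thus $\ell\le3\ell_0$. $\square$

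The next estimate is due to Hwang and To [HT]. We include a short proof.

**Lemma 10.** *A closed hyperbolic surface $Y$ with injectivity radius at least $\rho$ has gonality at least $\cosh(\rho/2)$.*

*Proof.* By continuity we may assume that $\rho$ is strictly less than the injectivity radius. Let $h$ be the genus of $Y$, and let $f:Y\to\mathbb P^1$ have degree $j\geq 2$. Let $Z$ be the normalization of the closure of
$$\{(x,y):x\ne y,\ f(x)=f(y)\}.$$
Both projections $x,y:Z\to Y$ have degree $j-1$.

Put $r=\operatorname{dist}(x,y)$ on $Z$. At a point where $f$ has local degree $e$, the branches of $Z$ through the diagonal are $y=\zeta x$ with $\zeta^e=1$ and $\zeta\ne1$. By Riemann–Hurwitz, $r$ has exactly $2h-2+2j$ zeros. Near each of them $r\asymp|z|$ in a local coordinate $z$.

Where $0<r\le\rho$, let $a,b\in\mathbb C$ be the $z$-derivatives of $x$ and $y$, measured in a unit frame parallel along the shortest geodesic joining them. Put
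$$E=|a|^2+|b|^2,\qquad G=|a-b|^2\le2E.$$
For endpoint displacements with normal components $\alpha,\alpha'$, the second variation of distance is $(\alpha^2+\alpha'^2)\coth r-2\alpha\alpha'/\sinh r$. Holomorphic maps are harmonic, so summing over the two coordinate directions gives
$$|\nabla r|^2=G,\qquad\Delta r=E\tanh(r/2)+\frac G{\sinh r},$$
where $\Delta$ now denotes the Laplacian in $z$.

Set
$$\varepsilon=\frac1{2\cosh(\rho/2)-2},\qquad P(r)=\frac{\varepsilon+1/2}{\cosh(r/2)}-\varepsilon.$$
Then $P(0)=1/2$ and $P(\rho)=0$. Define $F(r)=-\int_r^\rho P(t)\coth(t/2)\,dt$ for $r\le\rho$, and $F(r)=0$ for $r\geq\rho$. The function $F$ is locally $C^{1,1}$ on $(0,\infty)$, and $F(r)=\log r+O(1)$ near $0$. For $0<r<\rho$,
$$\Delta(F\circ r)=PE+P'\coth(r/2)\,G=-\varepsilon E+\frac{\varepsilon+1/2}{\cosh(r/2)}\Big(E-\frac G2\Big)\ge-\varepsilon E.$$

Each zero of $r$ contributes a point mass $2\pi$ to the distributional Laplacian, whose total mass is zero. Also $\int_ZE=2(j-1)\cdot4\pi(h-1)$. Hence
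$$2\pi(2h-2+2j)\le8\pi\varepsilon(j-1)(h-1).$$
This gives $j-1\ge1/(2\varepsilon)=\cosh(\rho/2)-1$. $\square$

**Proposition 11.** *There are absolute constants $c,C>0$ such that*
$$\ell\le8\log(A+1),\qquad k\le CAe^{-\ell/8},\qquad\operatorname{gon}(V)\ge c\,e^{\ell/12}.$$

*Proof.* The first bound follows from $e^{\ell/8}-1\le2s\le A$.

If $s>2\pi$, Lemma 8 gives $k\le A/s$. By Lemma 9, the injectivity radius of $\overline V$ is at least $\ell/6$, so Lemma 10 gives $\operatorname{gon}(V)\ge\cosh(\ell/12)$.

If $s\le2\pi$, then $\ell$ is bounded. In that case use $\operatorname{gon}(V)\ge1$, together with $k\le A/\pi+4$ from (1) and $A\ge\pi/3$. $\square$

## 5. Proofs of Theorem 2 and Corollary 3

We first reduce to Veech surfaces. In this section, "bounded" means bounded in terms of $(g,p)$.

**Lemma 12.** *To each Teichmüller curve $\mathbb H/\Gamma$ in $\mathcal M_{g,p}$ one can assign a Teichmüller curve $\mathbb H/\Gamma'$, generated by a Veech surface of bounded genus at least two, such that $\Gamma\subset\Gamma'$ has bounded index. The assignment is boundedly many to one.*

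*Proof.* Let $\Sigma_0$ be the union of $P$ and the zeros of $q$. Then $1\le|\Sigma_0|\le4g-4+2p$. Let $Y\to X$ be the branched cover associated with
$$\pi_1(X\setminus\Sigma_0)\to H_1(X\setminus\Sigma_0;\mathbb Z/4).$$
Its degree and genus are bounded. The $\pm1$ holonomy of $q$ factors through this quotient, so $q$ pulls back to a square $\omega^2$.

If $|\Sigma_0|\ge2$, the cover has local degree four over each point of $\Sigma_0$. All cone angles above $\Sigma_0$ are then at least $4\pi$. If $|\Sigma_0|=1$, then $g\ge2$ and the single point is already a zero of $q$. In both cases $\omega$ is holomorphic, and its zero set is exactly the preimage of $\Sigma_0$. In particular $Y$ has genus at least two.

The cover is characteristic, so affine maps lift. Thus $\Gamma$ is contained in the Veech group $\Gamma'$ of $(Y,\omega)$.

Let $F$ be the normal subgroup of affine maps of $Y$ with derivative $\pm I$. Its order is bounded by Hurwitz's theorem, and it contains the deck group. The affine group of $Y$ permutes the subgroups of $F$ by conjugation, so the normalizer of the deck group has bounded index. This normalizer descends to affine maps of $X$ preserving $\Sigma_0$. A further subgroup of index at most $|\Sigma_0|!$ fixes $P$ pointwise. So $[\Gamma':\Gamma]$ is bounded.

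The construction commutes with $\mathrm{GL}_2^+(\mathbb R)$. One recovers $(X,P,q)$ from $(Y,\omega)$, a subgroup of $F$, and an ordered subset of the image of the zeros. There are boundedly many such choices. $\square$

*Proof of Theorem 2.* A shortest hyperbolic element of $\Gamma$ has spectral radius $e^{\ell/2}$ and lies in $\Gamma'$. Theorem 1 and Lemma 12 give
$$A\le Ce^{\kappa\ell/2}$$
for some $\kappa$ depending only on $(g,p)$. Combining this with Proposition 11 gives (a), (b) and (d) with $\beta=1/(6\kappa)$. Part (c) follows from (b) and (1). For Veech surfaces we can apply Theorem 1 directly, without Lemma 12.

For the counting statement, it suffices to treat gonality, since $\operatorname{gon}\le\operatorname{genus}+1$. If $\operatorname{gon}(V)\le x$, Proposition 11 gives a hyperbolic element of $\Gamma\subset\Gamma'$ with spectral radius at most $\Lambda=Cx^6$.

Only boundedly many strata can contain $(Y,\omega)$. Fix one, of dimension $N$. The polynomial $\chi$ of Lemma 5 is monic and integral of degree $N$, with all roots of modulus at most $\Lambda$. So there are $O(\Lambda^{N^2})$ possibilities for $\chi$, and hence for $(K,\delta)$.

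For each possibility, Proposition 7 bounds the total area of the corresponding curves by $O(\Lambda^\kappa)$. Each curve has area at least $\pi/3$. So there are polynomially many in $x$, and Lemma 12 finishes the proof. $\square$

*Proof of Corollary 3.* If $\Gamma$ is generated by elliptic and parabolic elements, then $\pi_1(\overline V)$ is trivial. So $V$ has genus zero, and Theorem 2 applies.

For the second claim we use Frey's theorem [Fr]: a curve over a number field with infinitely many points of degree at most $D$ has gonality at most $2D$. By Theorem 2, only finitely many Teichmüller curves in $\mathcal M_{g,p}$ satisfy this bound. $\square$

## 6. Proof of Theorem 4

The Veech group of a reduced origami is its stabilizer in $\mathrm{SL}_2(\mathbb Z)$. Hence $K=\mathbb Q$ and
$$\frac\pi6|\mathcal O|\le A\le\frac\pi3|\mathcal O|.$$
By Theorem 1,
$$\text{a hyperbolic matrix fixing a point of }\mathcal O\text{ has spectral radius at least }c|\mathcal O|^{1/\kappa}.\tag{3}$$

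**(a)** There are relative cycles with periods $1$ and $i$. On them $e_\omega$ takes the value $1/n$, so $n$ divides every denominator. Lemma 5 and Proposition 11 give
$$n\le(4e^{\ell/2})^{N-2}\le\big(4(A+1)^4\big)^{N-2}.$$

**(b)** A given hyperbolic $\gamma$ has no fixed point once $|\mathcal O|$ is large, by (3).

A parabolic $\gamma$ is conjugate to $\pm T^j$ with $j\ne0$, so we may assume it equals this matrix. The cusps of $V$ correspond to the $\langle-I,T\rangle$-orbits in $\mathcal O$. An orbit containing a fixed point of $\gamma$ has at most $2|j|$ elements. So $\gamma$ has at most $2|j|\,k(V)$ fixed points.

An elliptic $\gamma$ lies in the stabilizer of a point $z_0\in\mathbb H$, a group of order at most six. The orbits of this group in $\mathcal O$ correspond to the points of $V$ above the image of $z_0$ in the modular curve. An orbit containing a fixed point of $\gamma$ gives an orbifold point. So $\gamma$ has at most $6k(V)$ fixed points.

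Now apply Theorem 2(b).

**(c)** We count faces, as in [JM]. First, no nonempty cyclically reduced word of length at most five in $T,S$ equals $\pm I$. Indeed, there is a homomorphism $\mathrm{PSL}_2(\mathbb Z)\to\mathbb Z/6$ sending $T$ to $1$ and $S$ to $-1$. A word of length at most five in its kernel has equal exponent sums in $T$ and $S$. Up to cyclic permutation and inversion, the word is $TS$, $(TS)^2$, $T^2S^2$ or a commutator. These have traces $3,7,6,3$.

Embed the orbit graph in an orientable surface of minimal genus $h$. The faces are discs. Every vertex has degree four, so face boundaries do not backtrack. Each face boundary therefore spells a cyclically reduced word fixing its initial vertex, and the word and the vertex determine the face.

By (b), there are $O(|\mathcal O|^{1-\beta})$ faces of length at most five. There are $2|\mathcal O|$ edges, so there are at most $4|\mathcal O|/6$ other faces. Euler's formula gives
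$$2-2h\le|\mathcal O|-2|\mathcal O|+\tfrac23|\mathcal O|+O(|\mathcal O|^{1-\beta}),$$
which proves (c).

**(d)** Fix a Schottky subgroup of $\mathrm{SL}_2(\mathbb Z)$, freely generated by $\gamma_1,\gamma_2,\gamma_3$, whose nontrivial elements are all hyperbolic. The spectral radius of a word in the $\gamma_i$ is at most exponential in its length. By (3), there is an integer $R\ge0$ with $2^R>c|\mathcal O|^\theta$ such that no nontrivial reduced word of length at most $2R$ fixes a point of $\mathcal O$. Here $c,\theta>0$ depend only on the stratum.

Let $|B|<2^R$. Form the graph on $B$ with one edge for each pair $(x,i)$ such that $x$ and $\gamma_ix$ both lie in $B$.

Suppose this graph has more than $2|B|$ edges. Repeatedly deleting vertices of degree at most two leaves a nonempty subgraph of minimum degree at least three. From any vertex of this subgraph there are at least $2^R$ nonbacktracking paths of length $R$. Their endpoints are distinct by the choice of $R$. This contradicts $|B|<2^R$.

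So the graph has at most $2|B|$ edges, and therefore
$$\sum_{i=1}^3|\gamma_iB\setminus B|\ge|B|.$$

Let $\partial B$ be the set of edges of the orbit graph leaving $B$. For $\gamma\in\{T^{\pm1},S^{\pm1}\}$ we have $|\gamma B\setminus B|\le|\partial B|$. For any $\gamma,\gamma'$,
$$|\gamma\gamma'B\setminus B|\le|\gamma B\setminus B|+|\gamma'B\setminus B|.$$
If $W$ is the total length of $\gamma_1,\gamma_2,\gamma_3$ as words in $T$ and $S$, it follows that $|B|\le W|\partial B|$. Take $\varepsilon_0=1/W$. $\square$
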